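\documentclass[12pt]{amsart}
\usepackage{amssymb}
\title[Factors of Higman--Thompson groups]
{Some classification results\\ for the $\mathrm{II}_1$ factors of Higman--Thompson groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\M}{{\mathbb M}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\hh}{{\mathcal H}}
\newcommand{\kk}{{\mathcal K}}
\newcommand{\II}{{\mathcal I}}
\newcommand{\XX}{{\mathcal X}}
\newcommand{\bU}{{\mathbf U}}
\newcommand{\bS}{{\mathbf S}}
\newcommand{\op}{{\mathrm{op}}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ov}{\mathbin{\overline{\otimes}}}
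\newcommand{\pl}{p_{\mathrm{left}}}
\newcommand{\pr}{p_{\mathrm{right}}}
\newcommand{\pc}{p_{\mathrm{coarse}}}

\begin{document}
\begin{abstract}
We solve the isomorphism problem for the von Neumann algebras of the
Higman--Thompson groups: $\LL V_{n,r}$ and $\LL V_{m,s}$ are isomorphic
if and only if the groups are, that is, $n=m$ and
$\gcd(n-1,r)=\gcd(n-1,s)$. These factors have trivial fundamental group,
and none of them is stably isomorphic to a factor $\LL T_{m,s}$.
In particular, Thompson's groups $T$ and $V$ have different
von Neumann algebras. We also prove primeness and unique prime
factorization for both families.
\end{abstract}
\maketitle

\section{Introduction}
The Higman--Thompson groups $V_{n,r}$ were classified by Higman \cite{Hi}
and Pardo \cite{Pa} (see also \cite{DM}). Much less is known about their
von Neumann algebras. Among Thompson's three groups, $F$ gives a McDuff
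factor \cite{Jo}, while $T$ and $V$ give full factors with the Haagerup
property \cite{HO,Fa}; see \cite{BZ,Hu} for higher arity. To our
knowledge it has remained open whether any two of the factors
$\LL V_{n,r}$ are non-isomorphic, whether $\LL T\cong\LL V$, and whether
these factors are prime. Here we answer the three questions, the last with
a factorization theorem like the one that Ozawa and Popa \cite{OP} proved
for products of hyperbolic groups. We first fix some notation.

For $n\geq2$ and $r\geq1$, let $X_{n,r}=\{1,\ldots,r\}\times\{1,\ldots,n\}^{\N}$.
A \emph{word} is a non-empty finite initial segment $w$ of a point of
$X_{n,r}$, and the points beginning with $w$ form a \emph{cylinder}.
A \emph{prefix map} is a homeomorphism between clopen sets which is
locally of the form $w\omega\mapsto w'\omega$. The prefix maps of
$X_{n,r}$ onto itself form the group $V_{n,r}$. Those preserving the
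cyclic order induced by the lexicographic order form the subgroup
$T_{n,r}$. Thus $V=V_{2,1}$ and $T=T_{2,1}$.

A clopen set is called \emph{proper} if it and its complement are
non-empty. For a subgroup $\La<V_{n,r}$ and a clopen set $S$, we write
$\La_S$ for the group of elements of $\La$ which are the identity on the
complement $S^c$. Let $\CC$ be the class of all subgroups $\La$ of the
groups $V_{n,r}$ such that
\begin{itemize}
\item[(a)] for all proper clopen sets $S,S'$ there is $g\in\La$ with $gS\subset S'$;
\item[(b)] $\La_S$ is non-trivial for some proper clopen set $S$.
\end{itemize}
This class contains all $V_{n,r}$ and $T_{n,r}$, and its members are ICC.
The amplification of a $\mathrm{II}_1$ factor $M$ by $t>0$ is denoted by $M^t$.

\begin{thm}\label{main}
Let $n,m\geq2$, $r,s\geq1$ and $t>0$. The following are equivalent.
\begin{enumerate}
\item $\LL V_{n,r}\cong(\LL V_{m,s})^t$.
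\item $t=1$, $n=m$ and $\gcd(n-1,r)=\gcd(n-1,s)$.
\item $t=1$ and $V_{n,r}\cong V_{m,s}$.
\end{enumerate}
\end{thm}

The equivalence of (2) and (3) is the theorem of Higman and Pardo, in the
form given in \cite{DM}. What we prove is that (1) implies (2). The same
argument separates the two families.

\begin{thm}\label{TV}
No factor $\LL V_{n,r}$ is isomorphic to an amplification of a factor $\LL T_{m,s}$.
\end{thm}

For tensor products we obtain the conclusion of \cite[Theorem 1]{OP}.

\begin{thm}\label{upf}
Let $\La_1,\ldots,\La_k\in\CC$, and suppose that
$\LL(\La_1\times\cdots\times\La_k)=P\ov Q$ with $P,Q$ of type
$\mathrm{II}_1$. Then there are $t>0$ and a partition
$\{1,\ldots,k\}=I\sqcup J$ into non-empty sets such that, up to unitary
conjugacy,
\[
P^t=\overline{\bigotimes}_{i\in I}\LL\La_i
\quad\text{and}\quad
Q^{1/t}=\overline{\bigotimes}_{j\in J}\LL\La_j .
\]
In particular, $\LL\La$ is prime for every $\La\in\CC$.
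\end{thm}

As in \cite{OP}, a weak containment of bimodules
can force a relatively compact operator to survive averaging over a
subalgebra. The averaged operator then yields a bimodule of finite
dimension. In \cite{OP} the weak containment is the Akemann--Ostrand
property. Here we use weak containment in the \emph{trivial} bimodule,
together with a spectral gap. Given a stable isomorphism between
$\LL\G$ and $\LL\La$, with $\G=V_{n,r}$ and $\La\in\CC$, this shows that
every $\LL\G_U$ intertwines into every $\LL\La_S$, for $U,S$ proper.

That statement alone distinguishes nothing, because any proper clopen set
can be moved inside any other. The main new step is to keep track of the
projections onto all the finite-dimensional bimodules at once. We prove
that they commute, and that they satisfy the relations of the events
``$h(U)\cap S=\emptyset$'' for a random homeomorphism $h$ between the two
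Cantor sets. The $\La$-orbit of $h(U)$ turns out not to be random, and
counting cylinders modulo $n-1$ gives the invariant.

The theorems have the following direct consequences.

\begin{cor}
The factors $\LL F$, $\LL T$ and $\LL V$ are pairwise not stably
isomorphic. Every $\LL V_{n,r}$ has trivial fundamental group.
\end{cor}

\begin{cor}
Let $\G_1,\ldots,\G_k$ and $\La_1,\ldots,\La_l$ be groups of the form
$V_{n,r}$. Then
\[
\LL(\G_1\times\cdots\times\G_k)\cong\LL(\La_1\times\cdots\times\La_l)^t
\]
if and only if $t=1$, $k=l$ and, after a permutation, $\G_i\cong\La_i$ for all $i$.
\end{cor}

Theorem \ref{main} is an analogue for von Neumann algebras of the
reconstruction theorems of Rubin \cite{Ru} and Matui \cite{Ma}, which
recover a Cantor set from the commutation relations in a group acting on
it. It contrasts with the recently announced isomorphism of the free
group factors \cite{OAI}, which we do not use. Our method does not
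classify the factors $\LL T_{n,r}$ among themselves, since it needs a
spectral gap for the subgroups $\G_U$ on at least one side.

Besides \cite{OP}, we use Popa's intertwining and spectral gap arguments
\cite{Po1,Po2}, the Gaussian deformation \cite{PS}, and the proper cocycle
of Farley and Hughes \cite{Fa,Hu}. Turning almost central vectors into
intertwiners by means of weak containment in the trivial bimodule is an
idea of Isono and Marrakchi \cite{IM}; see also \cite{BMO}. The proof of
Theorem \ref{upf} is close to their arguments, and to the notion of strong
primeness in \cite{Is}. The argument with amenable stabilizers in
Proposition \ref{gap} follows \cite{HO}. Lemmas \ref{dual} and \ref{tight}
are versions, at the level of projections, of lemmas of Vaes
\cite{Va1,Va2}. We include their proofs.

\section{Some Results on Higman--Thompson Groups}
Let $X=X_{n,r}$. A non-empty clopen set $U\subset X$ is a finite disjoint
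union of cylinders. Their number is well defined modulo $n-1$, and we
denote it by $[U]\in\Z/(n-1)$. This class is additive, and $[X]=r$. Every
non-empty clopen set contains strictly smaller non-empty clopen sets of
every class. Two non-empty clopen sets are related by a prefix map
exactly when they have the same class.

By a \emph{partition} we shall mean an ordered partition into $k\geq2$
non-empty clopen sets. The facts above give two properties of
$\G=V_{n,r}$.
\begin{itemize}
\item[(V1)] Partitions $(U_1,\ldots,U_k)$ and $(U'_1,\ldots,U'_k)$ lie in
the same $\G$-orbit if and only if $[U_i]=[U'_i]$ for all $i$. The
stabilizer of $(U_1,\ldots,U_k)$ is $\G_{U_1}\times\cdots\times\G_{U_k}$.
\item[(V2)] If $U_1,U_2$ are disjoint clopen sets with proper union, and
$W_1,W_2$ are disjoint non-empty clopen sets, then there is $\gamma\in\G$
with $\gamma U_1\subset W_1$ and $\gamma U_2\subset W_2$.
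\end{itemize}

The group $T_{n,r}$, and hence $V_{n,r}$, belongs to $\CC$. Condition (b)
is clear. For (a), take cylinders $A\subset S^c$ and $A'\subset S'$, and
write $A^c$ as a union of $k$ cyclically consecutive cylinders. Divide $X$
into $l>k$ cylinders, of which $k$ consecutive ones lie in $A'$. Since
$l-k\equiv1$ modulo $n-1$, we can divide $A$ into $l-k$ cylinders.
Matching the two divisions in cyclic order gives $g\in T_{n,r}$ with
$gA^c\subset A'$.

For $\La\in\CC$ and $N=\LL\La$, we put $N_S=\LL\La_S$. In particular
$N_\emptyset=\C1$.

\begin{lem}\label{comm}
For every clopen set $S$ we have $N_S'\cap N=N_{S^c}$. If $S$ is
non-empty, then $N_S$ is a $\mathrm{II}_1$ factor. If $(S_1,\ldots,S_k)$
is a partition, then only the scalars in $N$ commute with all the $N_{S_i}$.
\end{lem}
\begin{proof}
By (a) and (b), $\La_I$ is non-trivial for every non-empty clopen set $I$.
It is therefore infinite, as $I$ contains infinitely many disjoint such
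sets. If $g\notin\La_{S^c}$, there is a non-empty clopen set $I\subset S$
with $gI\cap I=\emptyset$. No non-trivial element of $\La_I$ commutes with
$g$, so $g$ has infinitely many $\La_S$-conjugates. All three assertions
follow.
\end{proof}

For a word $w$, let $x_w\colon\{1,\ldots,n\}^\N\to X$ be the map
$\omega\mapsto w\omega$. Let $D$ be the set of all the $x_w$, and let
$\XX=\{g\circ x : g\in V_{n,r},\ x\in D\}$. The group $V_{n,r}$ acts on
$\XX$, and $gD\triangle D$ is finite for every $g$. Hence
\[
b(g)=1_{gD}-1_D\in\ell_2(\XX;{\mathbb R})
\]
defines a cocycle. The stabilizer in $\La$ of a tuple
$(x_1,\ldots,x_k)\in\XX^k$ is $\La_{S^c}$, where $S$ is the union of the
images of the $x_i$.

\begin{lem}\label{full}
The cocycle $b$ is proper, and $\LL\La$ is full for every $\La\in\CC$.
\end{lem}
\begin{proof}
The set of words $w$ with $g\circ x_w\notin D$ is closed under taking
initial segments. If it has $j$ elements, then the minimal words outside
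it divide $X$ into $r+(n-1)j$ cylinders, and $g$ maps each of them onto a
cylinder by a single replacement of prefix. For each $j$ there are only
finitely many such $g$. Thus $b$ is proper.

By \cite{Ef}, it remains to show that $\La$ is not inner amenable. Fix
$\omega_0\in\{1,\ldots,n\}^\N$, and let $\mu_g$ be the average of the
point masses at $x(\omega_0)$ over $x\in gD\triangle D$. This is defined
for all but finitely many $g$. The sets $hgh^{-1}D\triangle D$ and
$h(gD\triangle D)$ differ in at most $2|hD\triangle D|$ points, so
$\|\mu_{hgh^{-1}}-h\mu_g\|\to0$ as $g\to\infty$. A conjugation invariant
mean on $\La\setminus\{e\}$ vanishes on finite sets, since $\La$ is ICC.
Integrating $\mu_g$ against it would give a $\La$-invariant probability
measure on $X$, which (a) forbids.
\end{proof}

A subalgebra $Q$ of a $\mathrm{II}_1$ factor $N$ has \emph{spectral gap}
in $N$ if there are unitaries $y_1,\ldots,y_k\in Q$ and $c>0$ such that
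\begin{equation}\label{eq:gap}
\sum_{i=1}^k\|y_i\xi-\xi y_i\|^2\geq c\|\xi\|^2
\end{equation}
for all $\xi\in L^2(N)\ominus L^2(Q'\cap N)$.

\begin{prop}\label{gap}
Let $\G=V_{n,r}$ and let $U$ be a proper clopen set. Then $\LL\G_U$ has
spectral gap in $\LL\G$.
\end{prop}
\begin{proof}
Give $X$ the metric $2^{-j}$, where $j$ is the length of the longest
common initial segment. Choose four disjoint cylinders $A_\sigma\subset U$
indexed by the letters $\sigma\in\{\alpha^{\pm1},\beta^{\pm1}\}$. Choose
prefix maps
\[
\alpha\colon U\setminus A_{\alpha^{-1}}\longrightarrow A_\alpha,\qquad
\alpha^{-1}\colon U\setminus A_{\alpha}\longrightarrow A_{\alpha^{-1}}
\]
onto strictly smaller subsets, each multiplying distances by at most
$1/2$. The unused parts of $A_{\alpha^{-1}}$ and $A_\alpha$ both have
class $[A_\alpha]+[A_{\alpha^{-1}}]-[U]$, so a prefix map carries the
first onto the second. This defines $\alpha\in\G_U$. Define $\beta$ in the
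same way, and let $\Sigma=\langle\alpha,\beta\rangle$.

A reduced word $\sigma_1\cdots\sigma_k$ contracts
$U\setminus A_{\sigma_k^{-1}}$ into $A_{\sigma_1}$, so $\Sigma$ is free.
Applying this to cyclically reduced words and their inverses, we see that
each $\sigma\in\Sigma\setminus\{e\}$ has exactly two fixed points
$\sigma^\pm$ in $U$, and that $\sigma^jx\to\sigma^+$ for all
$x\in U\setminus\{\sigma^-\}$. The stabilizer in $\Sigma$ of a point of
$U$ is cyclic. Indeed, the change of prefix length at that point is a
homomorphism into $\Z$, and an element of its kernel fixes a neighborhood
of the point.

Suppose that $g\in\G$ centralizes a non-amenable subgroup
$\Sigma_0<\Sigma$, and pick $\sigma\in\Sigma_0\setminus\{e\}$. Then $g$
fixes the attracting point of every non-trivial element of $\Sigma_0$. So
it fixes the orbit $\Sigma_0\sigma^+$ pointwise. This orbit is infinite
and $\sigma$-invariant, hence it accumulates at $\sigma^+$. A map
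$w\omega\mapsto w'\omega$ with $w\neq w'$ has at most one fixed point.
Therefore $g$ is the identity near $\sigma^+$. As $g$ commutes with
$\sigma$, it is the identity on $U$.

Thus $\Sigma$ acts by conjugation on $\G\setminus\G_{U^c}$ with amenable
stabilizers. Its representation on $\ell_2(\G\setminus\G_{U^c})$ is weakly
contained in the regular one, so it has no almost invariant vectors. This
is \eqref{eq:gap} for the unitaries given by $\alpha$ and $\beta$.
\end{proof}

\section{Some Results on Bimodules and Intertwining}
Let $N,M$ be $\mathrm{II}_1$ factors. An \emph{equivalence bimodule} is an
$N$--$M$ bimodule $\hh$ on which $N'=M^\op$. Its left and right dimensions
are finite. An isomorphism $M\cong N^t$ gives such a bimodule with
$\dim_N\hh=t$.

Let $A\subset N$ and $B\subset M$ be subfactors, possibly equal to $\C1$.
We write $A^c=A'\cap N$ and $B^c=B'\cap M$; in all our applications these
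are factors too. Define three projections on $\hh$:
\begin{itemize}
\item $\pl(A,B)$ projects onto the closed span of the $A$--$B$
subbimodules of finite dimension over $A$;
\item $\pr(A,B)$ does the same for finite dimension over $B$;
\item $\pc(A,B)$ does the same for the subbimodules on which the action
extends normally to $A\ov B^\op$.
\end{itemize}
Each of the three classes of subbimodules is stable under taking the
closure of the image by a bounded bimodule map. Hence
\begin{equation}\label{eq:central}
\begin{gathered}
\text{each of these projections belongs to }A\vee B^\op\\
\text{and commutes with }A,\ A^c,\ B^\op\text{ and }(B^c)^\op .
\end{gathered}
\end{equation}
If $A\subset A_1$ and $\kk\subset\hh$ is an $A$-submodule, then
$\dim_{A_1}\overline{A_1\kk}\leq\dim_A\kk$. So $\pl(A,B)$ increases with
$A$ and decreases with $B$, and the reverse holds for $\pr$. The
projection $\pc$ decreases in both variables. If $A$ is of type
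$\mathrm{II}_1$, a non-zero normal module over $A\ov B^\op$ has infinite
dimension over $B$, and so
\begin{equation}\label{eq:orth}
\pr(A,B)\,\pc(A,B)=0 .
\end{equation}
When $M=N$ and $\hh=L^2(N)$, the condition $\pl(A,B)\neq0$ is Popa's
intertwining relation $B\prec_NA$.

\begin{lem}\label{dual}
We have $\pl(A,B)\leq\pr(A^c,B^c)$ and $\pl(A,B)\leq\pc(A^c,B)$.
Symmetrically, $\pr(A,B)\leq\pl(A^c,B^c)$.
\end{lem}
\begin{proof}
Let $\kk\subset\hh$ be an $A$--$B$ subbimodule with $\dim_A\kk<\infty$.
Identify it with the space of rows $L^2(A)^lp$, for a projection
$p\in\M_l(A)$. The right action is then given by a unital homomorphism
$\theta\colon B\to p\M_l(A)p$. The rows of $p$ give vectors
$\xi_1,\ldots,\xi_l$ which generate $\kk$ over $A$. The column
$\xi=(\xi_i)$ belongs to the $A^c$--$B^c$ bimodule
\[
\II=\{\eta\in\hh^l : \theta(y)\eta=\eta y\text{ for all }y\in B\}.
\]
For $\eta,\eta'\in\II$, the normal functional
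$x\mapsto\langle\eta x,\eta'\rangle$ on $M$ is invariant under conjugation
by the unitaries of $B$. Averaging gives
\begin{equation}\label{eq:exp}
\langle\eta x,\eta'\rangle=\langle\eta E_{B^c}(x),\eta'\rangle\qquad(x\in M).
\end{equation}

Decompose $\II=\bigoplus_j\overline{\eta_jB^c}$, where
$\langle\eta_jx,\eta_k\rangle=\delta_{jk}\tau(q_jx)$ for $x\in B^c$ and
the $q_j\in B^c$ are projections. By \eqref{eq:exp} the same formula holds
for all $x\in M$. Hence
$\dim_{B^c}\II=\sum_j\tau(q_j)\leq l\dim_M\hh<\infty$. The coordinate maps
$\II\to\hh$ are bimodule maps, so each $\xi_i$ lies in the range of
$\pr(A^c,B^c)$.

Since $B$ is a factor, \eqref{eq:exp} also gives
$\langle a\xi y,\xi\rangle=\langle a\xi,\xi\rangle\tau(y)$ for $a\in A^c$
and $y\in B$. This functional is normal on $A^c\ov B^\op$, so each $\xi_i$
lies in the range of $\pc(A^c,B)$. Both ranges are invariant under $A$,
and thus both contain $\kk$.
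\end{proof}

Now let $N=\LL G$ for an ICC group $G$, and embed $\hh$ in $\ell_2(G)^l$
as a left $N$-module. For $K\subset G$, let $P_K$ be the projection onto
$\ell_2(K)^l$. The subgroups in the next lemma, including their
intersection, are assumed to be ICC or trivial.

\begin{lem}\label{tight}
Let $\Sigma<G$ and $\xi\in\hh$, and let $u$ range over the unitaries of $B$.
\begin{enumerate}
\item If $\pl(\LL\Sigma,B)\xi=\xi$, then
$\sup_u\|(1-P_{\Sigma K})(\xi u)\|\to0$ as the finite set $K$ increases to $G$.
\item If $\pl(\LL\Sigma,B)\xi=0$, then $\inf_u\|P_{\Sigma K}(\xi u)\|=0$
for every finite $K\subset G$.
\end{enumerate}
Consequently, for subgroups $\Sigma,\Sigma'<G$,
\begin{equation}\label{eq:meet}
\pl(\LL\Sigma,B)\wedge\pl(\LL\Sigma',B)=\pl(\LL(\Sigma\cap\Sigma'),B).
\end{equation}
\end{lem}
\begin{proof}
Let $\Tr$ be the canonical trace on the commutant of $\LL\Sigma$ in
$\B(\ell_2(G)^l)$. Call a vector \emph{$\Sigma$-tight} if it satisfies the
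conclusion of (1). Such vectors form a closed linear subspace.

To prove (1), we may therefore assume that $\xi$ lies in a subbimodule
whose projection $e$ has finite trace, and that $\|a\xi\|\leq C\|a\|_2$
for all $a\in\LL\Sigma$. Every $\xi u$ satisfies the same bound. Hence
\[
\|(1-P_{\Sigma K})(\xi u)\|^2\leq C^2\Tr(e(1-P_{\Sigma K})e),
\]
and the right-hand side tends to $0$.

For (2) we average as in \cite{OP}. Let $y_0$ be the compression of
$P_{\Sigma K}$ to $\hh_0=(1-\pl(\LL\Sigma,B))\hh$. It is positive and has
finite trace. Let $y$ be the element of least $\|\cdot\|_{2,\Tr}$ in the
weakly closed convex hull of the conjugates of $y_0$ by the unitaries of
$B^\op$. Then $y$ commutes with $\LL\Sigma$ and $B^\op$, and
$\langle y\xi,\xi\rangle\geq\inf_u\|P_{\Sigma K}(\xi u)\|^2$. If $y\neq0$,
a spectral projection of $y$ gives a non-zero subbimodule of $\hh_0$ of
finite dimension over $\LL\Sigma$. This is impossible, and (2) follows.

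By (1) and (2), the range of $\pl(\LL\Sigma,B)$ is exactly the space of
$\Sigma$-tight vectors. For finite $K,K'$, the set $\Sigma K\cap\Sigma'K'$
is a finite union of right cosets of $\Sigma\cap\Sigma'$. So a vector
which is both $\Sigma$-tight and $\Sigma'$-tight is
$(\Sigma\cap\Sigma')$-tight. This proves \eqref{eq:meet}.
\end{proof}

The next proposition plays the role of \cite[Proposition 11]{OP}.

\begin{prop}\label{loc}
Let $\La\in\CC$, let $\La'$ be ICC or trivial, and put
$N=\LL(\La\times\La')$. Let $Q\subset N$ be a subfactor with spectral gap.
Suppose that $P=Q'\cap N$ is a factor and $P\not\prec_N\LL\La'$. Then
$Q\prec_N\LL(\La_{S^c}\times\La')$ for every proper clopen set $S$.
\end{prop}
\begin{proof}
Put $B_S=\LL(\La_{S^c}\times\La')$, which is the relative commutant of
$\LL\La_S$ in $N$. By (a), it is enough to prove $Q\prec_NB_S$ for one
non-empty $S$. Suppose that this fails for all non-empty $S$.

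Consider the $N$--$N$ bimodule $\kk_S=L^2(N)\otimes_{B_S}L^2(N)$. Its
cyclic vector $1\otimes1$ defines the functional
$x\otimes y^\op\mapsto\tau(E_{B_S}(x)y)$. This is a pointwise limit of
convex combinations of the functionals $\langle xuy,u\rangle$, with $u$ a
unitary in $\LL\La_S$. Hence the action of
$N\otimes_{\mathrm{alg}}N^\op$ on $\kk_S$ extends to a representation of
the $C^*$-algebra $C^*(N,N^\op)\subset\B(L^2(N))$.

Take $y_i$ and $c$ as in \eqref{eq:gap}. The element
$\Delta=\sum_i|y_i-y_i^\op|^2$ of this $C^*$-algebra has spectrum in
$\{0\}\cup[c,\infty)$. Its spectral projection $e$ at $0$ thus belongs to
$C^*(N,N^\op)$, and $(y-y^\op)e=0$ for all $y\in Q$. So in $\kk_S$ the
range of $e$ consists of $Q$-central vectors. But
$\kk_S=L^2(\langle N,e_{B_S}\rangle)$ has no non-zero $Q$-central vector,
since a spectral projection of its absolute value would give
$Q\prec_NB_S$. Therefore \eqref{eq:gap} holds for \emph{all} $\xi\in\kk_S$.

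Let $\La\curvearrowright\mathcal A$ be the Gaussian action associated with
$\ell_2(\XX;{\mathbb R})$. The abelian algebra $\mathcal A$ is generated
by unitaries $\omega(\zeta)$ with
$\omega(\zeta+\zeta')=\omega(\zeta)\omega(\zeta')$ and
$\tau(\omega(\zeta))=\exp(-\|\zeta\|^2)$. Put
$\widetilde N=(\mathcal A\rtimes\La)\ov\LL\La'$. The formula
\[
\alpha_t(u_g\otimes x)=\omega(tb(g))u_g\otimes x\qquad(g\in\La,\ x\in\LL\La')
\]
defines trace preserving embeddings of $N$ into $\widetilde N$, which
converge pointwise in $\|\cdot\|_2$ to the inclusion as $t\to0$. By the
chaos decomposition, $L^2(\widetilde N)\ominus L^2(N)$ is a subbimodule of
$\bigoplus_{k\geq1}\ell_2(\XX^k)\otimes L^2(N)$. In view of the
stabilizers of $\La\curvearrowright\XX^k$, the latter is a direct sum of
bimodules $\kk_S$ with $S\neq\emptyset$. Hence \eqref{eq:gap} holds on all
of $L^2(\widetilde N)\ominus L^2(N)$.

For a unitary $u\in P$, the elements $\alpha_t(u)$ and $\alpha_t(y_i)$
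commute. Applying \eqref{eq:gap} to $\alpha_t(u)-E_N(\alpha_t(u))$ gives
\[
c\,\|\alpha_t(u)-E_N(\alpha_t(u))\|_2^2\leq4\sum_i\|y_i-\alpha_t(y_i)\|_2^2 .
\]
So for some $t>0$ and all unitaries $u=\sum_gu_g\otimes\hat u(g)$ in $P$,
\[
\sum_{g\in\La}e^{-2t^2\|b(g)\|^2}\|\hat u(g)\|_2^2
=\|E_N(\alpha_t(u))\|_2^2\geq\frac12 .
\]
Since $b$ is proper, there is a finite set $K\subset\La$ with
$\sum_{g\in K}\|\hat u(g)\|_2^2\geq1/4$ for all such $u$.
Lemma \ref{tight}(2), with $\xi=1$, now gives $P\prec_N\LL\La'$. This is a
contradiction.
\end{proof}

\section{Proofs of the Main Theorems}
Let $\G=V_{n,r}$ act on $X$, and let $\La\in\CC$ act on its Cantor set
$Y$. Put $M=\LL\G$ and $N=\LL\La$, and let $\hh$ be an $N$--$M$
equivalence bimodule. The letters $U,W$ will denote clopen subsets of $X$,
and $S,Z$ clopen subsets of $Y$. Define
\[
E(S,U)=\pl(N_S,M_U)\wedge\pr(N_S,M_U).
\]
The group $\La\times\G$ acts on $\hh$ by $\xi\mapsto u_g\xi u_\gamma^*$,
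and this unitary conjugates $E(S,U)$ to $E(gS,\gamma U)$. For the trivial
bimodule $\ell_2\G$, one may think of $E(S,U)$ as the projection onto
$\ell_2(\{g:gU=S\})$. The following proposition says that a general $\hh$
behaves in the same way.

\begin{prop}\label{key}
The projections $E(S,U)$ commute with each other. Let
$\bU=(U_1,\ldots,U_k)$ be a partition of $X$. For a $k$-tuple
$\bS=(S_1,\ldots,S_k)$ of clopen subsets of $Y$, put
$E(\bS,\bU)=\prod_iE(S_i,U_i)$. Then these projections are mutually
orthogonal and $\sum_{\bS}E(\bS,\bU)=1$. The tuples $\bS$ with
$E(\bS,\bU)\neq0$ are partitions of $Y$ and form a single $\La$-orbit.
This orbit depends only on the $\G$-orbit of $\bU$.
\end{prop}
\begin{proof}
By Lemmas \ref{comm} and \ref{dual} we may define
\[
F(S,U)=\pl(N_{S^c},M_U)=\pr(N_S,M_{U^c}),
\]
so that $E(S,U)=F(S^c,U)\wedge F(S,U^c)$. The projections $F(S,U)$ are
equivariant under $\La\times\G$ and decrease in both variables. They equal
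$1$ if $S$ or $U$ is empty. By \eqref{eq:meet} and its right-handed
version,
\begin{equation}\label{eq:add}
\begin{split}
F(S\cup S',U)&=F(S,U)\wedge F(S',U),\\
F(S,U\cup U')&=F(S,U)\wedge F(S,U').
\end{split}
\end{equation}
A $\mathrm{II}_1$ factor has no non-zero finite-dimensional module, so
\begin{equation}\label{eq:zero}
F(Y,U)=0=F(S,X)\quad\text{whenever }S,U\neq\emptyset .
\end{equation}
By \eqref{eq:central}, $F(S,U)$ belongs to $N_{S^c}\vee M_U^\op$ and
commutes with $N_S$, $N_{S^c}$, $M_U^\op$ and $M_{U^c}^\op$. Finally,
Lemma \ref{comm} and the equality $N'=M^\op$ give the following principle.
\begin{itemize}
\item[$(*)$] An operator on $\hh$ is scalar if it commutes with $N$ and
with all $M_{U_i}^\op$ for some partition $(U_i)$ of $X$. The same holds
with the roles of $N$ and $M$ exchanged.
\end{itemize}

\medskip\noindent
\emph{Step 1. If $S$ and $U$ are proper, then $F(S,U)\neq0$.}

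As a right $M$-module, $\hh$ is a space of columns $eL^2(M)^l$. Only the
trace of the projection $e$ matters, so we may take
$e\in\M_l(M_{U^c})$. Then $N=e\M_l(M)e$ contains the copy $Q=M_Ue$ of
$M_U$. It has spectral gap in $N$ by Proposition \ref{gap}, and its
relative commutant $e\M_l(M_{U^c})e$ is a $\mathrm{II}_1$ factor.
Proposition \ref{loc}, with $\La'$ trivial, gives $Q\prec_NN_{S^c}$. As an
$N$--$M_U$ bimodule, $L^2(N)$ embeds in $\hh^l$. Hence
$\pl(N_{S^c},M_U)\neq0$ on $\hh$.

\medskip\noindent
\emph{Step 2. If $U_1,U_2$ are disjoint, non-empty and have proper union, then}
\begin{equation}\label{eq:sep}
\bigvee_S F(S^c,U_1)F(S,U_2)=1 .
\end{equation}

Let $W$ be contained in $U_2$ or in $U_2^c$. Then $F(S^c,W)$ lies in
$N_S\vee M_W^\op$, so it commutes with $F(S,U_2)$. In particular, the
terms in \eqref{eq:sep} are projections.

Fix a proper $S$. The projection $\bigvee_{W\neq\emptyset}F(S^c,W)$ is
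non-zero by Step 1, and it commutes with $M^\op$, $N_S$ and $N_{S^c}$. By
$(*)$ it equals $1$. By monotonicity, we may restrict this supremum to the
sets $W$ contained in $U_2$ or in $U_2^c$. Since $F(S,U_2)\neq0$, one of
these non-empty sets satisfies $F(S^c,W)F(S,U_2)\neq0$. If $W\subset U_2$,
this product would be dominated by $F(S^c,W)\wedge F(S,W)=F(Y,W)=0$. So
$W$ is disjoint from $U_2$.

By (V2), there is $\gamma\in\G$ with $\gamma U_1\subset W$ and
$\gamma U_2\subset U_2$. Monotonicity and equivariance then give
$F(S^c,U_1)F(S,U_2)\neq0$. The left-hand side of \eqref{eq:sep} is
therefore non-zero. It commutes with $N$ by equivariance, and with the
right actions of $M_{U_1}$, $M_{U_2}$ and $M_{(U_1\cup U_2)^c}$. By $(*)$
it equals $1$.

\medskip\noindent
\emph{Step 3. If $Z$ and $U$ are proper, then $F(Z,U)=\pc(N_Z,M_U)$.}

Write $q=\pc(N_Z,M_U)$. Lemma \ref{dual} gives $F(Z,U)\leq q$. For the
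converse, split $U=U_1\sqcup U_2$ into non-empty sets and apply
\eqref{eq:sep} to the pair $(U_1,U^c)$. Consider one of its terms,
$F(S^c,U_1)F(S,U^c)$. If $S\cap Z=\emptyset$, this term is dominated by
$F(Z,U_1)$. Otherwise, by \eqref{eq:orth}, it is dominated by
\[
F(S\cap Z,U^c)=\pr(N_{S\cap Z},M_U)\leq1-\pc(N_{S\cap Z},M_U)\leq1-q .
\]
Thus $F(Z,U_1)\vee(1-q)=1$. The projection $F(Z,U_1)$ belongs to
$N_{Z^c}\vee M_{U_1}^\op$, so it commutes with $q$. It follows that
$q\leq F(Z,U_1)$. Likewise $q\leq F(Z,U_2)$, and \eqref{eq:add} gives
$q\leq F(Z,U)$.

\medskip\noindent
\emph{Step 4. All the projections $F(S,U)$ commute.}

Let $(Z_i)$ and $(W_j)$ be partitions of $Y$ and $X$. By Step 3,
$F(Z_i,W_j)$ belongs to $N_{Z_i}\vee M_{W_j}^\op$. On the other hand,
every $F(Z_{i'},W_{j'})$ commutes with $N_{Z_i}$ and $M_{W_j}^\op$. So the
projections $F(Z_i,W_j)$ commute with each other. By \eqref{eq:add}, any
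two projections $F(S,U)$ and $F(S',U')$ are products of these, once the
partitions are fine enough. In particular, the $E(S,U)$ commute.

\medskip\noindent
\emph{Step 5. Conclusion.}

Let $U$ be proper, and split $U=U_1\sqcup U_2$ into non-empty sets. By
Steps 2 and 4, the products
\[
F(S_1^c,U_1)\,F(S_1,U^c)\,F(S_2^c,U_2)\,F(S_2,U^c)
\]
have supremum $1$ as $S_1,S_2$ vary. By \eqref{eq:add}, each such product
is dominated by $E(S_1\cup S_2,U)$. If $Z=S\setminus S'$ is non-empty, then
\[
E(S,U)E(S',U)\leq F(Z,U^c)F(Z,U)=F(Z,X)=0 .
\]
Hence the $E(S,U)$ are mutually orthogonal with sum $1$. The same then
holds for the $E(\bS,\bU)$.

Suppose that $E=E(\bS,\bU)\neq0$. For $i\neq j$ we have
\[
E\leq F(S_i\cap S_j,U_i^c)F(S_i\cap S_j,U_j^c)=F(S_i\cap S_j,X).
\]
With $Z=(\bigcup_iS_i)^c$, we also have $E\leq\prod_iF(Z,U_i)=F(Z,X)$.
Finally, $E\leq F(S_i^c,U_i)$ for each $i$. By \eqref{eq:zero}, the $S_i$
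are disjoint, cover $Y$ and are non-empty.

The sum of the $E(\bS',\bU)$ over $\bS'$ in the $\La$-orbit of $\bS$
commutes with $N$ and with every $M_{U_i}^\op$. By $(*)$ it equals $1$, so
no other orbit occurs. The last assertion follows from $\G$-equivariance.
\end{proof}

We can now read off the invariants.

\begin{proof}[Proof of Theorem \ref{main}]
Assume (1). Put $\La=V_{m,s}$, and let $\hh$ be an equivalence bimodule
with $\dim_N\hh=t$. Lemma \ref{dual} gives $E(S^c,U^c)=E(S,U)$, so
$E(S,U)$ is the projection attached to the partitions $(S,S^c)$ and
$(U,U^c)$. By Proposition \ref{key} and (V1), there is a well-defined map
$\kappa\colon\Z/(n-1)\to\Z/(m-1)$ such that
\[
\kappa([U])=[S]\quad\text{whenever $U$ is proper and }E(S,U)\neq0 .
\]
The definition of $E(S,U)$ is symmetric in the two groups. Applying the
proposition to the conjugate bimodule therefore gives an inverse of
$\kappa$.

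Any $k\geq2$ classes $a_1,\ldots,a_k$ with sum $r$ are realized by a
partition of $X$, and the proposition gives $\sum_i\kappa(a_i)=s$. The
cases $k=2$ and $k=3$ read
\[
\kappa(a)+\kappa(r-a)=s=\kappa(a')+\kappa(a'')+\kappa(r-a'-a'').
\]
Taking $a=a'+a''$ shows that $\kappa$ is additive, and then $\kappa(r)=s$.
Thus there is a group isomorphism $\Z/(n-1)\to\Z/(m-1)$ carrying $r$ to
$s$. So $n=m$, and comparing the orders of $r$ and $s$ gives
$\gcd(n-1,r)=\gcd(n-1,s)$.

It remains to prove that $t=1$. Let $\bU,\bS$ be partitions with
$\kk=E(\bS,\bU)\hh\neq0$. Put
\[
N_{\bS}=N_{S_1}\ov\cdots\ov N_{S_k},\qquad M_{\bU}=M_{U_1}\ov\cdots\ov M_{U_k}.
\]
Then $\kk$ is an $N_{\bS}$--$M_{\bU}$ bimodule, and $N_{\bS}$ is the von
Neumann algebra of the stabilizer $\La_{\bS}$ of $\bS$. By
Proposition \ref{key},
\[
\hh=\bigoplus_{g\in\La/\La_{\bS}}u_g\kk ,
\]
so the representation of $\La$ on $\hh$ is induced from $\kk$. This has
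two consequences. First, $\dim_{N_{\bS}}\kk=\dim_N\hh=t$. Second, a
bimodule endomorphism of $\kk$ induces an operator on $\hh$ commuting with
$N$ and $M_{\bU}^\op$. By $(*)$, the bimodule $\kk$ is irreducible.

The algebras $N_{S_i}\vee M_{U_i}^\op$ acting on $\kk$ commute with each
other and generate $\B(\kk)$, so they are factors. By the definition of
$E(S_i,U_i)$, the space $\kk$ contains a non-zero $N_{S_i}$--$M_{U_i}$
subbimodule of finite dimension on both sides. Hence it contains an
irreducible one, and these factors are of type I. It follows that
\[
\kk\cong\kk_1\otimes\cdots\otimes\kk_k,\qquad
t=\prod_{i=1}^k\dim_{N_{S_i}}\kk_i ,
\]
where $\kk_i$ is an irreducible $N_{S_i}$--$M_{U_i}$ bimodule.

The case $k=2$ shows that each non-zero $E(S,U)\hh$ is a multiple of a
single irreducible $N_S$--$M_U$ bimodule. Denote the left dimension of
that bimodule by $d(S,U)$. For general $k$, the inclusion
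$\kk\subset E(S_i,U_i)\hh$ gives $\dim_{N_{S_i}}\kk_i=d(S_i,U_i)$. By
equivariance and Proposition \ref{key}, $d(S,U)$ depends only on the
$\G$-orbit of $U$. It therefore has the same value $d$ for all proper
cylinders $U$. A partition of $X$ into $k$ cylinders now gives $t=d^k$.
Such partitions exist for infinitely many $k$, so $d=1$ and $t=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TV}]
Suppose that an equivalence bimodule exists with $\La=T_{m,s}$. Let $\bU$
be a partition of $X$ into $k\geq3$ cylinders, and choose $\bS$ with
$E(\bS,\bU)\neq0$. By (V1), every reordering of $\bU$ lies in the
$\G$-orbit of $\bU$. By Proposition \ref{key}, every reordering of $\bS$
then lies in the $\La$-orbit of $\bS$. So the subgroup $\La_0<\La$ of
elements permuting the sets $S_i$ maps onto the symmetric group of
degree $k$.

The sets $S_i$ cut the cyclically ordered set $Y$ into finitely many
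maximal arcs, each contained in one $S_i$. The group $\La_0$ permutes
these arcs and preserves their cyclic order. Hence it acts on them, and so
on $\{S_1,\ldots,S_k\}$, through a cyclic group. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upf}]
Put $N=\LL(\La_1\times\cdots\times\La_k)$, and let $\La'$ be the product
of the first $k-1$ groups. By Lemma \ref{full} and
\cite[Corollary 2.3]{Co}, the factor $N$ is full, and hence so are $P$ and
$Q$. By \cite[Theorem 2.1]{Co}, a full $\mathrm{II}_1$ factor has spectral
gap in itself. Thus $P$ and $Q$ have spectral gap in $N=P\ov Q$.

We claim that $P\prec_N\LL\La'$ or $Q\prec_N\LL\La'$. Suppose not. Fix a
proper clopen set $S$ for $\La_k$, and put $A=\LL((\La_k)_S)$. By
Proposition \ref{loc}, both $\pl(A^c,P)$ and $\pl(A^c,Q)$ are non-zero on
$L^2(N)$. By Lemma \ref{dual}, so are $\pr(A,Q)$ and $\pc(A,Q)$. The
projection $\pc(A,Q)$ commutes with $P^\op$ and $Q^\op$, so it belongs to
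$N$. It also commutes with $A$ and $A^c$, so it equals $1$ by
Lemma \ref{comm}. This contradicts \eqref{eq:orth} and proves the claim.

For $k=1$, the claim says that $P$ or $Q$ is finite-dimensional, so no
such decomposition exists. For $k\geq2$ we argue by induction as in
\cite{OP}. Say $P\prec_N\LL\La'$. We use \cite[Proposition 12]{OP} in the
following form: if $P\prec M_1$ inside a tensor product $M_1\ov M_2$ of
$\mathrm{II}_1$ factors, and the relative commutant of $P$ is a factor,
then a unitary conjugates $P$ into $M_1^t$ for some decomposition
$M_1^t\ov M_2^{1/t}$. So we may assume that $P\subset(\LL\La')^t$. With
$Q_1=P'\cap(\LL\La')^t$, we get
\[
Q=Q_1\ov(\LL\La_k)^{1/t},\qquad(\LL\La')^t=P\ov Q_1 .
\]
If $Q_1$ is finite-dimensional, the conclusion holds with $J=\{k\}$.
Otherwise, apply the induction hypothesis to $\LL\La'=P^{1/t}\ov Q_1$ and
adjoin $k$ to the set $J$ that it provides.
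\end{proof}

\end{document}
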